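\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\newcommand{\ud}{\mathrm{d}}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\Nus}{\mathrm{Nu}}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal W}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Prandtl--Batchelor selection for steady convection]
{Prandtl--Batchelor selection and the one-quarter law for steady convection in a disk with a rigid wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the steady Boussinesq equations in a disk heated from below, with
the no-slip condition on a wall at rest. For every sufficiently small fixed
Prandtl number and all large Rayleigh numbers, we construct solutions whose
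Nusselt number is comparable to $\Ra^{1/4}$. Outside a layer of width
$\Ra^{-1/4}$, their temperature and vorticity are constant up to exponentially
small errors, and a Wood-type formula relates the rotation of the core to the
thermal layer. In this setting, the result confirms the description of laminar
convection proposed by Pillow, Batchelor, and Weinbaum. The proof uses a degree
computation for a circular boundary layer, a quotient estimate for a flow that
vanishes at the wall, and a cancellation that prevents a loss of derivatives.
No higher-order expansion is needed.
\end{abstract}
\maketitle

\section{Introduction}

Two predictions have accompanied the laminar theory of convection since the
work of Pillow \cite{Pi} and Batchelor \cite{B54}. The first is that a steady
cell at large Rayleigh number $\Ra$ has an isothermal core of constant
vorticity. The second is that, between rigid walls, the heat transport grows
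like $\Ra^{1/4}$.

Neither can be checked by a local boundary layer calculation. The core is
driven by the buoyancy of the layer, and the layer is swept along the wall by
the core. Moreover, the fluid must complete a circuit along a wall at rest
without separating. The question is therefore whether the Boussinesq equations
with no-slip walls have any solutions of this kind.

We show that they do, for a horizontal circular cylinder heated from below and
filled with a fluid of small, fixed Prandtl number. The core rotates rigidly
with an angular speed $\Omega$ of order $\Ra^{1/2}$, and
\begin{equation}\label{wood}
 \pi\Omega^2=(1+o(1))\,\Ra\int_{B_1}x_1\Psi T\,\ud x
 \qquad\text{as }\Ra\to\infty,
\end{equation}
where $\Psi$ is the stream function and $T$ the temperature.

\medskip
\noindent\emph{Relation with Prandtl--Batchelor theory.}
The selection of a constant-vorticity core \cite{B56,Wo} was justified in a
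disk by Fei, Gao, Lin, and Tao \cite{FGLT}. See \cite{DIN} for the boundary
layer in other domains and \cite{GXX} for the selection of inviscid limits.
Our starting point is the work of Gao, Lin, and Zhao \cite{GLZ} on MHD flow in
a disk. There a transported scalar, the magnetic potential, acts back on the
eddy. Its nonaxisymmetric modes are expelled from the core, angular averaging
selects the rotation, and periodic transport supplies the coercivity. We apply
this idea with the temperature in place of the magnetic potential. In
\cite{FGLT,DIN,GLZ} the wall moves, and the layer is a small perturbation of a
nonzero velocity. Here the layer has the same amplitude as the core and
degenerates at the wall.

\medskip
\noindent\emph{Relation with convection and heat transport.}
Weinbaum \cite{We} treated the circular cylinder by a linearized boundary
layer model and found a rotating isothermal core for heating from below. The
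core problem is reviewed in \cite{Os}; for a cavity heated from the side, the
accepted core is stratified \cite{Gi}. Flywheel motion at small Prandtl number
was identified by Jones, Moore, and Weiss \cite{JMW} and, in circular geometry,
by Proctor \cite{Pro}. The reduction to a circular flow in Section~2 follows
their idea. The exponent $1/4$ also occurs in the model of Busse and Clever
\cite{BC} and in the theory of Grossmann and Lohse \cite{GL}. These studies
are formal or numerical.

The rigorous theory for rigid walls includes bifurcation from conduction
\cite{Rab} and upper bounds on heat transport \cite{DC,CNO}. Stress-free walls
have no leading-order velocity layer and behave differently; see
\cite{CC,WG} for steady rolls, \cite{DJLW} for upper bounds, and \cite{FP} for a
lower bound under stochastic forcing. We know of no earlier construction, in a
bounded container with no-slip walls and at a fixed finite Prandtl number, of
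solutions whose heat transport grows like a power of $\Ra$.

\medskip
\noindent\emph{Relation with steady boundary layers.}
The pairing of an energy estimate with a positivity estimate goes back to Guo
and Nguyen \cite{GN}. For walls at rest, Prandtl expansions with inflow data
were justified by Guo and Iyer \cite{GI} and by Gao and Zhang \cite{GZ}; we use
their device of dividing the stream function by the background velocity.
G\'erard-Varet and Maekawa \cite{GVM} and Chen, Wu, and Zhang \cite{CWZ} treat
periodic perturbations of a prescribed shear layer. Those perturbations are
small with the viscosity. In our problem the mean flow is unknown, and the
perturbation is not small with $\Ra^{-1}$.

\medskip
In the unit disk $B_1$ we consider
\begin{equation}\label{RB}
\left\{
\begin{aligned}
&\Pra^{-1}\,\mathbf u\cdot\nabla\mathbf u+\nabla p=\Delta\mathbf u+\Ra\,T\mathbf e_2,
 \qquad\nabla\cdot\mathbf u=0,\\
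&\mathbf u\cdot\nabla T=\Delta T,\\
&\mathbf u|_{\partial B_1}=0,\qquad T|_{\partial B_1}=g(\theta).
\end{aligned}\right.
\end{equation}
The main case is $g=-\sin\theta$, for which $(\mathbf u,T)=(0,-x_2)$ is the
conduction state. We write $\mathbf u=(\partial_2\Psi,-\partial_1\Psi)$ with
$\Psi|_{\partial B_1}=0$. If $T_c$ is the harmonic extension of $g$, the Nusselt
number is
\[
 \Nus=\int_{B_1}|\nabla T|^2\,\ud x\Big/\int_{B_1}|\nabla T_c|^2\,\ud x .
\]
For $g=-\sin\theta$ it equals $1+\pi^{-1}\int_{B_1}u_2T\,\ud x$.

\begin{theorem}\label{main}
Let $g$ be smooth, with $g(\theta+\pi)=-g(\theta)$ and with first harmonic
$-\sin\theta$. There are $\Pra_0,c,C>0$, depending only on $g$, such that for
$0<\Pra\le\Pra_0$ and $\Ra\ge\Pra^{-16}$, problem \eqref{RB} has a smooth
solution with
\begin{equation}\label{nu}
 c\,\Ra^{1/4}\le\Nus\le C\,\Ra^{1/4}.
\end{equation}
For some $\Omega\in[\frac12\Ra^{1/2},C\Ra^{1/2}]$, and with
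$y=\Ra^{1/4}(1-r)$, this solution satisfies
\begin{equation}\label{core}
\begin{aligned}
 |T|+\Ra^{-3/4}|\operatorname{curl}\mathbf u-2\Omega|&\le Ce^{-cy},\\
 \Ra^{-1/2}|\mathbf u-\Omega r\,\mathbf e_\theta|&\le C\big(e^{-cy}+\Ra^{-1/4}\big)
\end{aligned}
\end{equation}
throughout $B_1$. For each fixed $\Pra\le\Pra_0$, formula \eqref{wood} holds.
\end{theorem}

\begin{remark}
The higher harmonics of $g$ may be large. The circular geometry and the
smallness of $\Pra$ are essential to the proof. We make no claim about flat
plates, large Prandtl numbers, uniqueness, or dynamical stability.
\end{remark}

\noindent\emph{Three main points of the proof.}

\smallskip
\noindent\emph{1. A circular layer without reversed flow.}
At leading order, the mean velocity and the first harmonic of the temperature
solve two coupled ordinary differential equations. The buoyancy torque changes
sign infinitely often, so the velocity is not obviously positive. A monotone
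quantity shows that the temperature decays essentially as fast as its phase
turns. This gives positivity and a nonzero Leray--Schauder degree.

\smallskip
\noindent\emph{2. Coercivity at a wall at rest.}
An angular mode $k$ has a viscous sublayer of relative width
$(\Pra/|k|)^{1/3}$. We divide the stream function by the mean velocity plus a
small multiple of this width. The real and imaginary parts of the resulting
identity give an estimate that is uniform in $k$ and $\Ra$.

\smallskip
\noindent\emph{3. A cancellation at top order.}
The linear estimate controls a Wronskian better than the velocity itself, and
a direct treatment of the quadratic term loses a fraction of a derivative. We
divide the highest derivative of the stream function by the ratio of the full
tangential velocity to its mean. The Wronskian then only acquires a bounded
factor. Related cancellations are familiar from the unsteady Prandtl equations
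\cite{AWXY}.

\smallskip
Section~2 constructs the circular layer, and Section~3 contains the linear
estimates. Section~4 solves the nonlinear problem, and Section~5 deduces
Theorem~\ref{main}.

\section{Construction of the leading-order layer}

\subsection{Stream-function and polar formulations}

Put $\mu=\Pra$ and $\eps=\Ra^{-1/4}$. Throughout, $\mu$ is small and
$\eps\le\mu^4$. Constants in $\lesssim$ and $O(\cdot)$ are independent of $\mu$,
$\eps$, and the Fourier indices. We dilate the disk by $1/\eps$, and from now
on $\nabla,\Delta,\partial_1$ refer to the dilated Cartesian variables. With
$r=1-\eps y$, $\mathbf e_y=-\mathbf e_r$, and
$\partial_\tau=\eps r^{-1}\partial_\theta$,
\[
 \nabla=\mathbf e_y\partial_y+\mathbf e_\theta\partial_\tau,\qquad
 \Delta=\partial_y^2-\frac\eps r\partial_y+\partial_\tau^2,\qquad
 [f,h]:=\frac{f_yh_\theta-f_\theta h_y}{r}.
\]
Up to sign, the bracket is $\eps^{-1}$ times the Cartesian Jacobian. Set
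$\psi=\eps\Psi$ and $\omega=\Delta\psi$, so that the physical vorticity is
$-\eps^{-3}\omega$. Then \eqref{RB} becomes
\begin{equation}\label{scaled}
 \mu^{-1}[\psi,\omega]=\Delta\omega-\partial_1T,\qquad[\psi,T]=\Delta T,
\end{equation}
with $\psi=\psi_y=0$ and $T=g$ at $y=0$.

We seek $\psi$ with only even angular modes and $T$ with only odd ones. Let
$\langle\cdot\rangle$ be the angular mean, $Pf=f-\langle f\rangle$,
$\tilde\psi=P\psi$, and $\tilde\omega=\Delta\tilde\psi$. Define $U$ and $G$ by
$\langle\psi\rangle_y=rU$ and $G=\langle\omega\rangle_y$. Then
\begin{equation}\label{UG}
 \langle\omega\rangle=rU'-2\eps U,\qquad
 U'=-r^{-3}\int_y^{1/\eps}r^2G\,\ud y',\qquad U(0)=0 .
\end{equation}
System \eqref{scaled} is equivalent to the case $t=1$ of
\begin{align}
 \mu^{-1}\big(U\tilde\omega_\theta-r^{-1}G\tilde\psi_\theta
 +tP[\tilde\psi,\tilde\omega]\big)&=\Delta\tilde\omega-tP\partial_1T,\label{eqw}\\
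 UT_\theta+t[\tilde\psi,T]&=\Delta T,\label{eqT}
\end{align}
together with the integrated mean equation
\begin{equation}\label{eqG}
 G=\mathcal G(\tilde\psi,T):=-\langle T\cos\theta\rangle
 -\frac1{\mu r}\langle\tilde\psi_\theta\tilde\omega\rangle .
\end{equation}
We use the weights $\sigma=\min(1,y)$ and $\rho=e^{\gamma y}$. The absolute
constant $\gamma>0$ is fixed small enough for \eqref{Thdecay} and
Lemma~\ref{scalar} below.

\subsection{Solvability of the profile equations}

If we drop $\tilde\psi$ and $\eps$, and write the first harmonic of $T$ as
$-\operatorname{Im}(\Theta(y)e^{i\theta})$, we obtain
\begin{equation}\label{ode}
\begin{gathered}
 U''=\tfrac12\operatorname{Im}\Theta,\qquad\Theta''=iU\Theta\qquad(y>0),\\
 U(0)=b,\quad\Theta(0)=1,\quad U'(\infty)=\Theta(\infty)=0,
\end{gathered}
\end{equation}
with $b=0$. The wall speed $b\ge0$ serves as a homotopy parameter.

Let $U$ be continuous and bounded, with $\inf U/\sigma>0$. We have
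$\int|v|^2\lesssim\int(|v'|^2+\sigma|v|^2)$ on $H^1_0(0,\infty)$. Adding real and
imaginary parts, the Lax--Milgram lemma gives a unique solution $\Theta\in H^1$
of $\Theta''=iU\Theta$, $\Theta(0)=1$. The same estimate with the weight
$\rho^6$ gives, for small $\gamma$,
\begin{equation}\label{Thdecay}
 \|\rho^3\Theta\|_{H^1(0,\infty)}\le C(\sup U)\qquad\text{if }U\ge\sigma/20,
\end{equation}
and continuous dependence on $U\in L^\infty$ in this norm. Also
\begin{equation}\label{pq}
 -\bar\Theta\Theta'(y)=\int_y^\infty\big(|\Theta'|^2+iU|\Theta|^2\big).
\end{equation}
Thus $\Theta$ has no zero, and we may write
\[
 \Theta=R-iI=|\Theta|e^{-i\vartheta},\qquad-\Theta'/\Theta=p+iq,
\]
where $p,q>0$, $\vartheta(0)=0$, and $\vartheta'=q$.

\begin{lemma}[Decay and phase]\label{phase}
\leavevmode
\begin{enumerate}
\item[(a)] The function $\sqrt p\,|\Theta|e^{\vartheta}$ is nonincreasing.
\item[(b)] $p\le0.78\,(\sup U)^{1/2}$, and
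$q(y)\ge\inf_{[y,\infty)}U/(2\sup p)$.
\item[(c)] If $0.99\le U\le1.2$ on $[y,\infty)$, then $p(y),q(y)\in[0.66,0.82]$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{pq}, the logarithmic derivative of $p|\Theta|^2$ is
$-(p^2+q^2)/p\le-2q$. This proves (a). The bound for $q$ in (b) follows from
\eqref{pq} and $|\Theta|'=-p|\Theta|$.

For the other claims, translate the point to $0$ and normalize $\Theta(0)=1$.
Let $\zeta=(1-y/L)_+^2$ and $Z=\int_y^\infty U\zeta$. Since $R''=UI$ and $I(0)=0$,
\[
 p(0)=\int(R'\zeta'+I'Z)\le p(0)^{1/2}\Big(\int(\zeta'^2+Z^2)\Big)^{1/2}.
\]
Hence $p(0)\le4/(3L)+(\sup U)^2L^3/63$. The choice $L=2.3(\sup U)^{-1/2}$
proves (b).

For (c), let $z=\sqrt{1.095\,i}$, whose real and imaginary parts equal
$0.7399\ldots$. The Wronskian of $\Theta$ and $e^{-zy}$ gives
$p(0)+iq(0)-z=i\int(U-1.095)\Theta e^{-zy}$. By \eqref{pq},
\[
 |p(0)+iq(0)-z|\le0.105\,\big(q(0)/0.99\big)^{1/2}(2\operatorname{Re}z)^{-1/2}
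 \le0.087\,q(0)^{1/2}.
\]
It follows that $q(0)\le0.82$, and then that the left side is below $0.079$.
\end{proof}

Let $y_*$ and $y_\pi$ be the points where $\vartheta=\pi/2$ and $\vartheta=\pi$,
and put $a=U(\infty)$. Consider the conditions
\begin{equation}\label{cone}
 \inf U/\sigma>\tfrac1{20},\qquad a^2>\tfrac5{16},\qquad
 \sup U<1.2\,a,\qquad\inf_{[y_*,\infty)}U>0.99\,a .
\end{equation}

\begin{lemma}[A priori bounds for the profile]\label{apriori-ode}
If a solution of \eqref{ode} with $b\ge0$ satisfies \eqref{cone} with weak
inequalities, then it satisfies \eqref{cone}. Moreover, $a^2\le1+b^2$ and
$U\ge\min(b,0.99a)$.
\end{lemma}
\begin{proof}
Replace $(U,\Theta)$ by $(a^{-1}U,\Theta)(y/\sqrt a)$. Then $U(\infty)=1$ and
$U''=-\Lambda I$, where $\Lambda=1/(2a^2)\le1.6$. Put $D(y)=\int_y^\infty U'^2$.
Integrating $UU''=-\Lambda R''$ twice gives
\begin{equation}\label{energy-ode}
 UU'+D=-\Lambda R',\qquad U^2=1+2\int_y^\infty D-2\Lambda R .
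\end{equation}
At $y=0$ the second identity gives $a^2\le1+b^2$.

\smallskip
\noindent\textbf{Step 1.} \emph{The tail.}
By Lemma~\ref{phase}, $|\Theta|\le1.14e^{-\vartheta}$ on $[y_*,\infty)$. On this
interval, $e^{-\vartheta}\cos\vartheta$ is smallest at $\vartheta=3\pi/4$ and
largest at $\vartheta=7\pi/4$. Thus
\begin{equation}\label{tail}
 s:=\Lambda|\Theta(y_\pi)|\le0.08,\qquad
 -0.123\le\Lambda R\le0.006\quad\text{on }[y_*,\infty).
\end{equation}
In particular, $U^2\ge0.988>0.99^2$ on $[y_*,\infty)$. For $y\ge y_\pi$ we have
$|U'|\le(s/0.66)e^{-0.66(y-y_\pi)}$, so
\[
 D(y_\pi)\le0.14s,\qquad\int_{y_\pi}^\infty D\le0.009 .
\]
At $y_\pi$ we have $R<0$ and $\Lambda R'=ps$. Hence \eqref{energy-ode} gives
$U(y_\pi)\ge1$ and $-0.96s\le U'(y_\pi)<0$.

\smallskip
\noindent\textbf{Step 2.} \emph{The first maximum.}
The function $U$ is concave on $[0,y_\pi]$. Let $y_1$ be its maximum point on
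$[y_*,y_\pi]$, and put $U_1=U(y_1)$ and $D_1=D(y_1)$. Then
\[
 D_1\le D(y_\pi)+|U'(y_\pi)|\,(U_1-U(y_\pi))\le0.34s .
\]
On the other hand, Lemma~\ref{phase}(a),(c) gives
\begin{equation}\label{slope}
 -\Lambda R'(y_*)=\Lambda q(y_*)|\Theta(y_*)|
 \ge0.66\,(0.66/0.82)^{1/2}e^{\pi/2}s\ge2.8s .
\end{equation}
By \eqref{energy-ode}, this excludes $y_1=y_*$. Thus $U$ increases on $[0,y_1]$,
which gives the last claim of the lemma. Since $y_\pi-y_*\le\pi/1.32$, we have
\[
 (y_\pi-y_*)D_1\le0.065,\qquad\int_{y_1}^\infty D\le0.074 .
\]
Therefore $\sup U^2\le1+0.148+0.246<1.2^2$.

\smallskip
\noindent\textbf{Step 3.} \emph{The core speed.}
On $[0,y_1]$, concavity gives $D\le D_1+U'(U_1-U)$, and hence
\begin{equation}\label{conc}
 -\Lambda R'\le U_1U'+D_1 .
\end{equation}
With \eqref{slope} this yields $U'(y_*)\ge2.05s$. Since $U(0)\ge0$, concavity
gives $y_*\le1.2/(2.05s)$. So $y_*D_1\le0.2$ and $y_1D_1\le0.265$. Integrate
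\eqref{conc} over $[0,y_1]$ and use \eqref{energy-ode} at $y_1$:
\[
 \Lambda\le U_1^2+\Lambda R(y_1)+y_1D_1
 =1+2\int_{y_1}^\infty D-\Lambda R(y_1)+y_1D_1\le1.536 .
\]
Thus $a^2>5/16$.

Finally, $U\ge0.99\min(1,y/y_*)$ and $p\le0.86$. Lemma~\ref{phase}(b) and
$\int_0^{y_*}q=\pi/2$ then give $y_*\le6$. In the original variables,
$U\ge0.99a\min(1,\sqrt a\,y/6)\ge\sigma/15$.
\end{proof}

Let $X=L^2((0,\infty),\rho^4\,\ud y)$. For $G_0\in X$ set
\[
 U_0(y)=-\int_0^\infty\min(y,y')G_0(y')\,\ud y',\qquad
 \mathcal F_b(G_0)=\tfrac12\operatorname{Im}\Theta,
\]
where $\Theta$ corresponds to $U=b+U_0$. By \eqref{Thdecay}, this map into $X$ is
continuous, and compact on bounded sets, as long as $U\ge\sigma/20$. Its fixed
points solve \eqref{ode}.

\begin{proposition}\label{degree-ode}
There is a bounded open set $\mathcal U\subset X$ such that $U_0$ satisfies
\eqref{cone} for $G_0\in\mathcal U$, and
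\[
 \eta_0:=\inf_{G_0\in\partial\mathcal U}\|G_0-\mathcal F_0(G_0)\|_X>0,\qquad
 \deg(\mathrm{Id}-\mathcal F_0,\mathcal U,0)=1 .
\]
\end{proposition}
\begin{proof}
Fix a large $B$. The pairs $(b,G_0)\in[0,B]\times X$ for which $b+U_0$
satisfies \eqref{cone} form a relatively open set $\mathcal O$. By
Lemma~\ref{apriori-ode} and \eqref{Thdecay}, the fixed points in
$\overline{\mathcal O}$ are bounded and lie in $\mathcal O$. Intersect
$\mathcal O$ with a large ball. The Leray--Schauder degree on the slice
$\mathcal O_b$ is then independent of $b$.

If $0.8B\le U\le2B$, rescaling $y$ in \eqref{Thdecay} gives
$\|\Theta\|_X\lesssim B^{-1/4}$. At $b=B$ this applies to all fixed points, by
Lemma~\ref{apriori-ode}. It also applies to the closed unit ball of $X$, which
lies in $\mathcal O_B$. So $\mathcal F_B$ maps this ball into its interior and has
no fixed point outside it, and the degree is $1$. Take $\mathcal U=\mathcal O_0$.
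Compactness gives $\eta_0>0$.
\end{proof}

\subsection{Admissible mean flows}

From now on, $\int$ without limits denotes
$(2\pi)^{-1}\int_0^{2\pi}\int_0^{1/\eps}(\cdot)\,r\,\ud y\,\ud\theta$, and
$\|\cdot\|$ is the corresponding $L^2$ norm. Fix a smooth $\chi(r)\in[0,1]$ with
$\chi=0$ for $r\le1/2$ and $\chi=1$ for $r\ge3/4$. Let $X_\eps$ be the space of
bounded radial functions on $\{r\le3/4\}$, with norm
\[
 \|G_1\|_{X_\eps}=\|\rho^2G_1\|+\eps^{-10}\|\rho G_1\|_{L^\infty}.
\]
Given $G_0\in\overline{\mathcal U}$ and $\|G_1\|_{X_\eps}\le1$, we set
\begin{equation}\label{glue}
 G=G_0\ \text{ for }r>3/4,\qquad G=G_1\ \text{ for }r\le3/4,
\end{equation}
and define $U$ by \eqref{UG}. Then $|U'-U_0'|\lesssim\eps\rho^{-1}+\eps^9$, so
$|U-U_0|\lesssim\eps\sigma$. Hence, for a fixed $C_1$,
\begin{equation}\label{adm}
 \|\rho^2G\|\le C_1,\qquad\rho|G|\le\eps^{10}\ \text{ for }r\le3/4,\qquad U\ge\sigma/40 .
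\end{equation}
We call $G$ \emph{admissible} if \eqref{adm} holds. This is a convex condition.
By \eqref{UG}, it implies
\begin{equation}\label{Ubounds}
\begin{gathered}
 U\lesssim\sigma,\qquad|U'|\lesssim\rho^{-1},\qquad
 \|(1+y)\nabla^2U\|_{L^2(r\ge1/2)}\lesssim1,\\
 \eps|U'|+r|\nabla^2U|\lesssim\eps^{10}\quad\text{for }r\le3/4 .
\end{gathered}
\end{equation}

\section{Linear stability estimates for the nonzero modes}

In this section $G$ is admissible. A function \emph{has mode $k$} if it is a
radial function times $e^{ik\theta}$, and $f_k$ is the component of $f$ with
mode $k$. For $k\ne0$ put
\[
 \lambda_k=|k|/\mu,\qquad\delta_k=\lambda_k^{-1/3},\qquad\sigma_k=\sigma+\delta_k .
\]
We omit the index of $\lambda$ and $\delta$ when only one mode is involved.

If $f$ has mode $k\ne0$, then
\begin{equation}\label{modes}
 \eps|k||f|\le r|\nabla f|,\qquad
 |f(y)|^2\le\frac2\eps\int_y^{1/\eps}|\nabla f|^2r\,\ud y'.
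\end{equation}
The functions $(\partial_1\pm i\partial_2)f$ have modes $k\pm1$, so also
\begin{equation}\label{modes2}
 \eps|k||\nabla f|\lesssim r|\nabla^2f|\qquad(|k|\ge2).
\end{equation}
For $f\in H_0^1$, Hardy's inequality gives $\|f/y\|\lesssim\|\nabla f\|$.
Integration from the wall gives $|f|\lesssim y^{1/2}\|\nabla f\|$ for $r\ge1/2$.
Together with \eqref{Ubounds} and \eqref{modes}, it also gives
\begin{equation}\label{trace}
 \sup_{r\ge1/2}\frac{|f|}{(1+y)^{1/2}}+\|(1+y)U'f\|+\|f\nabla^2U\|
 \lesssim\delta^{-1/2}\|\sigma_k\nabla f\| .
\end{equation}

\subsection{Energy and positivity estimate for velocity}

Let $\phi,h\in H^2_0$ have an even mode $k\ne0$, and write
$\W(f,\phi)=f\phi_y-f_y\phi$. We use three norms:
\begin{align*}
 N_k(\phi)&=\|\sigma_k^{-1/2}\nabla^2\phi\|+\lambda^{1/2}\|\partial_\tau\phi\|
 +\lambda^{1/3}\|\nabla\phi\|,\\
 N_k^+(\phi)&=N_k(\phi)+\lambda^{1/2}\|\sigma_k^{-1}\W(U,\phi)\|,\\
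 |h|_k&=\|\sigma_k^{1/2}\nabla^2h\|+\lambda^{1/2}\|\sigma_k\nabla h\| .
\end{align*}
Since $G/r=\Delta U-2\eps U'/r$, the operator
$\Delta^2\phi-\mu^{-1}ik(U\Delta\phi-G\phi/r)$ has the form
\[
 \mathcal L_k(\phi,h)=\int\nabla^2\phi:\nabla^2\bar h
 +\frac{ik}\mu\int(U\nabla\phi-\phi\nabla U)\cdot\nabla\bar h
 -\frac2\mu\int U'\partial_\tau\phi\,\bar h .
\]
The last term is small. Indeed,
$\|\partial_\tau\phi/(1+y)\|\lesssim\min(\|\partial_\tau\phi\|,\eps|k|\|\nabla\phi\|)$.
By \eqref{trace} and $\eps\le\mu^4$,
\begin{equation}\label{cor}
\begin{aligned}
 \mu^{-1}\int|U'\partial_\tau\phi\,h|
 &\lesssim\mu^{-1}\min\big(|k|^{-5/6},\eps|k|^{1/3}\big)N_k(\phi)|h|_k\\
 &\le\mu N_k(\phi)|h|_k .
\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{Lsplit}
 \mathcal L_k(\phi,h)=\frac{ik}\mu\int\W(U,\phi)\bar h_y+O\big(N_k(\phi)|h|_k\big).
\end{equation}

\begin{proposition}\label{shear}
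For small $\mu$, we have
$N_k^+(\phi)\lesssim\sup_{|h|_k\le1}|\mathcal L_k(\phi,h)|$.
\end{proposition}
\begin{proof}
Let $\eta\in(0,1)$ be a small constant. Put $V=U+\eta\delta$, $\xi=\phi/V$, and
\[
 \mathsf E=\int V|\nabla^2\xi|^2,\qquad\mathsf P=\lambda\int UV|\nabla\xi|^2,\qquad
 \mathsf S=\mathsf E+\mathsf P .
\]
Only constants written $C_\eta$ depend on $\eta$.

For $\ell\le1$, Hardy's inequality gives
$\int_0^\ell f^2\lesssim\int_0^{2\ell}y^2f'^2+\int_\ell^{2\ell}f^2$. Take
$f=|\nabla\xi|$ and $\ell=s\delta$, and use $U\gtrsim\ell$ for $y\ge\ell$. We get
\begin{equation}\label{interp}
 \|\nabla\xi\|^2\lesssim\delta\,(s\mathsf E+s^{-2}\mathsf P)\qquad(0<s\le1/\delta).
\end{equation}
With $s=1$, Hardy's inequality and \eqref{trace} now give
\begin{equation}\label{xi}
\begin{gathered}
 \|\sigma_k\nabla\xi\|\lesssim\delta^{3/2}\mathsf S^{1/2},\qquad
 \|U'\xi\|+\|\xi\nabla^2U\|\lesssim\delta\,\mathsf S^{1/2},\\
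 \|\nabla\xi\|+\|U'\xi/\sigma_k\|\lesssim\delta^{1/2}\mathsf S^{1/2}.
\end{gathered}
\end{equation}
Moreover, $U\nabla\phi-\phi\nabla U=UV\nabla\xi-\eta\delta\,\xi\nabla U$ and
$\eta\sigma_k\lesssim V\lesssim\sigma_k$. Leibniz' rule and \eqref{xi} yield
\begin{equation}\label{equiv}
 N_k^+(\phi)+|\xi|_k\le C_\eta\mathsf S^{1/2}.
\end{equation}

We have
$\mathcal L_k(\phi,\xi)=\mathsf E+i\operatorname{sgn}(k)\mathsf P+J_1+J_2+J_3+J_4$,
where
\begin{gather*}
 J_1=2\int(\nabla U\otimes\nabla\xi):\nabla^2\bar\xi,\qquad
 J_2=\int\xi\nabla^2U:\nabla^2\bar\xi,\\
 J_3=-\frac{ik}\mu\eta\delta\int U'\xi\bar\xi_y,\qquad
 J_4=-\frac2\mu\int U'\partial_\tau\phi\,\bar\xi .
\end{gather*}
Since $\|\nabla^2\xi\|^2\le\mathsf E/(\eta\delta)$, the bounds \eqref{xi} and
\eqref{cor} give
\[
 |J_2|\le C_\eta\delta^{1/2}\mathsf S,\qquad|J_3|\lesssim\eta\mathsf S,\qquad
 |J_4|\le C_\eta\mu\mathsf S .
\]
Next, $\operatorname{Re}J_1=-\int\Delta U|\nabla\xi|^2$. For $r\ge1/2$ we use
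$|\nabla\xi|^2\lesssim\|\nabla\xi\|\|\nabla^2\xi\|\le C_\eta\mathsf S$, and for
$r\le1/2$ we use \eqref{modes2}. By \eqref{Ubounds},
$|\operatorname{Re}J_1|\le C_\eta\delta^{1/2}\mathsf S$. Finally, \eqref{interp}
with $s=\eta^{-1/5}$ gives
\[
 |J_1|\le C(\eta\delta)^{-1/2}\|\nabla\xi\|\mathsf E^{1/2}
 \le\tfrac12\mathsf P+C\eta^{-3/5}\mathsf E .
\]
Set $\mathsf R=|\mathcal L_k(\phi,\xi)|+(C\eta+C_\eta\mu^{1/6})\mathsf S$. The real
part of the identity gives $\mathsf E\le\mathsf R$, and the imaginary part gives
$\mathsf P\le2\mathsf R+C\eta^{-3/5}\mathsf E$. Hence
\[
 \mathsf S\le C_\eta|\mathcal L_k(\phi,\xi)|+(C\eta^{2/5}+C_\eta\mu^{1/6})\mathsf S .
\]
Choose first $\eta$ and then $\mu$ small, and apply \eqref{equiv}.
\end{proof}

\subsection{Weighted estimate for temperature and vorticity}

For $\kappa\in\{1,1/\mu\}$, $j\in\{1,2\}$, and $v$ of mode $k\ne0$, put
$d=(\kappa|k|)^{-1/3}$ and
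\[
 M^\kappa_{k,j}(v)=\|\rho^j\nabla v\|+d^{-3/2}\|\rho^j(\sigma+d)^{1/2}v\| .
\]
The dual norm is
\[
 M^{\kappa,*}_{k,j}(F)=\sup\Big\{\Big|\int\rho^{2j}F\bar w\Big|:\
 w\in H_0^1\text{ has mode }k,\ M^\kappa_{k,j}(w)\le1\Big\}.
\]
If $M^\kappa_{k,j}(v)\le1$, the one-dimensional Sobolev inequality and
\eqref{modes} give
\begin{equation}\label{Msup}
 \|\rho^jv\|\le d,\qquad\sup_{r\ge1/2}\rho^j|v|\lesssim d^{1/2},\qquad
 \rho^j|v|\lesssim\eps^{-1/2},\qquad|v|\lesssim\rho^{-1/2}.
\end{equation}

\begin{lemma}\label{scalar}
If $v\in H^1$ has mode $k\ne0$ and $i\kappa kUv-\Delta v=F$, then
\[
 M^\kappa_{k,j}(v)\lesssim M^{\kappa,*}_{k,j}(F)+(d^{-1}+\eps|k|)^{1/2}\,|v|_{y=0}.
\]
\end{lemma}
\begin{proof}
Let $\ell=(d^{-1}+\eps|k|)^{-1}$. The lift $v|_{y=0}(1-y/\ell)_+$ has norm at
most $C\ell^{-1/2}|v|_{y=0}$, and the operator is bounded from $M^\kappa_{k,j}$
to its dual. So we may assume that $v\in H^1_0$. Test with $\rho^{2j}\bar v$ and
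take real and imaginary parts:
\[
 \|\rho^j\nabla v\|^2+d^{-3}\|\rho^jU^{1/2}v\|^2
 \le2\Big|\int\rho^{2j}F\bar v\Big|+8\gamma\|\rho^j\nabla v\|\|\rho^jv\| .
\]
Poincar\'e's inequality on $y<d$ and the bound $U\ge\sigma/40$ show that the
left side controls $d^{-2}\|\rho^jv\|^2$, with an absolute constant. Since
$d\le1$, the last term is absorbed for small $\gamma$.
\end{proof}

\section{Solvability of the nonlinear equations}

We measure $(\tilde\psi,T)$ by the following sums over $k\ne0$:
\begin{align*}
 \mathbb E&=\mu^{-1/3}\sum|k|^5N_k(\psi_k),\\
 \mathbb V&=\sum\big(|k|M^{1/\mu}_{k,2}(\omega_k)+|k|^4M^{1/\mu}_{k,1}(\omega_k)\big),\\
 \mathbb H&=\sum\big(|k|M^1_{k,2}(T_k)+|k|^{14/3}M^1_{k,1}(T_k)\big).
\end{align*}

\subsection{Quadratic estimates}

In this subsection $f\in H^3\cap H^2_0$ has an even mode $m\ne0$, and
\[
 Z(f)=\mu^{-1/3}N_m(f)+M^{1/\mu}_{m,1}(\Delta f),\qquad A(f)=\frac{\chi f_y}{rU}.
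\]

\begin{lemma}[Pointwise bounds]\label{point}
If $Z(f)\le1$, then $|\nabla f|\lesssim\rho^{-1/2}+\eps|m|$ and
\begin{align}
 &|f|\lesssim\mu^{8/15}r\sigma,\label{p1}\\
 &\sigma^{-1}|\nabla f|+(1+y)|\nabla^2f|\lesssim m^2\mu^{1/5}&&(r\ge1/2),\label{p2}\\
 &\eps^{-1}|m||\nabla f|+\eps^{-2}r|\nabla^2f|\lesssim m^2\mu^{8/15}&&(r\le3/4).\label{p3}
\end{align}
\end{lemma}
\begin{proof}
We have $\|\nabla f\|\le\mu^{2/3}$ and
\[
 \|\nabla^2f\|^2=\|\Delta f\|^2\le\|\sigma_m^{-1/2}\Delta f\|\|\sigma_m^{1/2}\Delta f\|
 \lesssim\mu^{5/6}.
\]
For $r\ge1/2$, the one-dimensional Sobolev inequality therefore gives
$|\nabla f|\lesssim\mu^{13/24}$ and $|\Delta f|\lesssim\mu^{5/24}$. The purely
normal components of $\nabla^2f$ and $\nabla^3f$ are determined by $\Delta f$ and
the other components, so
\begin{equation}\label{hess}
 |\nabla^2f|\lesssim|\Delta f|+\frac{\eps|m|}r|\nabla f|,\qquad
 |\nabla^3f|\lesssim|\nabla\Delta f|+\frac{\eps|m|}r|\nabla^2f| .
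\end{equation}
Let $Y=(\log\mu)^2$. Since $13/24>8/15$ and $5/24>1/5$, integration from the
wall proves \eqref{p1} and \eqref{p2} for $y\le Y$.

Put $F=f_y+\eps|m|f/r$. Then
\[
 (r^{|m|+1}F)_y=r^{|m|+1}\Delta f,\qquad(r^{-|m|}f)_y=r^{-|m|}F .
\]
By \eqref{Msup}, $|\Delta f|\lesssim\rho^{-1/2}$. Integrating the first identity
from the center gives $|F|\lesssim\rho^{-1/2}\min(1,r/\eps)$, and so
$|F|/r\lesssim\rho^{-1/4}$. For $y\ge Y$, the second identity then gives
\[
 |f(y)|/r\lesssim|f(Y)|+\int_Y^y\rho^{-1/4}\,\ud y'\lesssim\mu^{8/15}.
\]
This proves \eqref{p1}. Hence $|\nabla f|\lesssim\rho^{-1/2}+\eps|m|\mu^{8/15}$
everywhere, and \eqref{hess} gives the remaining bounds.
\end{proof}

Write $A=A(f)$. If $Z(f)\le1$, then \eqref{p2} and \eqref{Ubounds} imply
\begin{equation}\label{Abounds}
\begin{gathered}
 |A|+y|\nabla A|+(1+y)|(UA)_y|\lesssim m^2\mu^{1/5},\\
 |\nabla^2A|\lesssim m^2\mu^{1/5}y^{-2}+\sigma^{-1}\big(|\nabla^3f|+m^2|\nabla^2U|\big).
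\end{gathered}
\end{equation}
By Hardy's inequality, every $\phi\in H_0^1$ then satisfies
\begin{equation}\label{Wcrude}
 \|\nabla(A\phi)\|+\|\sigma^{-1}\W(UA,\phi)\|\lesssim m^2\mu^{1/5}\|\nabla\phi\| .
\end{equation}

The symmetrized inertial term is
\begin{align*}
 \mathcal B(f,\phi;h)&=-\frac1\mu\int\big([f,\Delta\phi]+[\phi,\Delta f]\big)\bar h\\
 &=\frac1\mu\int\big([f,\nabla\phi]+[\phi,\nabla f]\big)\cdot\nabla\bar h,
\end{align*}
where the brackets act on Cartesian components. If $k=m+l$ and $k,l\ne0$, then
each of $|k|,|l|,|m|$ is at most twice the product of the other two. We use
this without further comment.

\begin{lemma}[Inertial terms]\label{inertia}
Let $\phi,h\in H_0^2$ have nonzero even modes $l$ and $k=m+l$. Then
\begin{gather}
 N_k(A\phi)\lesssim m^4\mu^{1/9}Z(f)N_l(\phi),\label{mult}\\
 \Big|\mathcal B(f,\phi;h)-\frac{ik}\mu\int\W(UA,\phi)\bar h_y\Big|
 \lesssim|m|^3\mu^{1/30}Z(f)N_l(\phi)|h|_k,\label{Bmain}\\
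 |\mathcal B(f,\phi;h)|\lesssim|k||m|^3\mu^{1/30}Z(f)N_l(\phi)|h|_k .\label{Bcrude}
\end{gather}
\end{lemma}
\begin{proof}
Normalize $Z(f)=N_l(\phi)=|h|_k=1$. The last two terms of $N_k(A\phi)$ are
bounded by \eqref{Abounds}, \eqref{Wcrude}, and
$\partial_\tau(A\phi)=(k/l)A\partial_\tau\phi$. For the first term, recall that
$A$ is supported in $r\ge1/2$. Hardy's inequality holds with any nonincreasing
weight, so
\[
 \big\|\sigma_l^{-1/2}\big(|\nabla^2\phi|+|\nabla\phi|/y+|\phi|/y^2\big)\big\|_{L^2(r\ge1/2)}
 \lesssim1 .
\]
This handles every contribution except the one from the last term of
\eqref{Abounds}. For that term, integration from the wall gives, for $r\ge1/2$,
\[
 |\phi|\lesssim\min\big(y^{3/2}(y+\delta_l)^{1/2},\,y^{1/2}\delta_l\big)
 \lesssim\delta_l^{1/3}\sigma^{3/2}(1+y)^{1/2}.
\]
By \eqref{hess} and \eqref{Ubounds}, the function
$(1+y)^{1/2}(|\nabla^3f|+m^2|\nabla^2U|)$ has norm $O(m^2)$ in $L^2(r\ge1/2)$.
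This proves \eqref{mult}.

For $r\ge1/2$ we have
\begin{gather*}
 \partial_\theta\nabla\phi=il\nabla\phi+O(|\nabla\phi|),\qquad
 \partial_\theta\nabla f=O(|m||\nabla f|),\\
 \partial_y\nabla f=f_{yy}\mathbf e_y+O(\eps|m||\nabla f|),\qquad
 \chi f_{yy}/r=(UA)_y+O(\eps|\nabla f|),
\end{gather*}
and $\eps|\phi_\theta|\le|\nabla\phi|$. For $r\le3/4$, \eqref{p3} and
\eqref{modes2} give
\[
 |[f,\nabla\phi]|+|[\phi,\nabla f]|
 \lesssim\eps^{-1}\big(|\nabla f||\nabla^2\phi|+|\nabla\phi||\nabla^2f|\big)
 \lesssim m^2\mu^{8/15}|\nabla^2\phi| .
\]
Splitting with $\chi$ and using \eqref{p1}--\eqref{p2}, we obtain
\begin{align*}
 [f,\nabla\phi]+[\phi,\nabla f]={}&il\,\W(UA,\phi)\mathbf e_y
 +il\,UA\,\partial_\tau\phi\,\mathbf e_\theta\\
 &+O\big(m^2\sigma(\mu^{8/15}|\nabla^2\phi|+\mu^{1/5}|\nabla\phi|)\big).
\end{align*}
Pair this with $\mu^{-1}\nabla\bar h$, and use $\|\sigma\nabla h\|\le\mu^{1/2}$,
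$\|\nabla^2\phi\|\lesssim1$, and $\|\nabla\phi\|\le\mu^{1/3}$. The error term
contributes $O(m^2\mu^{1/30})$, because
$\frac8{15}=\frac15+\frac13=\frac12+\frac1{30}$. The tangential term
contributes $O(m^2\mu^{1/5}|l/k|^{1/2})$. Finally, \eqref{Wcrude} gives
$\mu^{-1}\int|\W(UA,\phi)h_y|\lesssim m^2\mu^{1/30}$. Writing $l=k-m$ proves
\eqref{Bmain} and \eqref{Bcrude}.
\end{proof}

\begin{lemma}[Transport terms]\label{transport}
Let $v$ have mode $l\ne0$, and let $k=m+l\ne0$. For $\kappa\in\{1,1/\mu\}$,
\begin{align}
 M^{\kappa,*}_{k,j}(\kappa[f,v])&\lesssim|m|^3\mu^{1/30}Z(f)M^\kappa_{l,j}(v)
 \qquad(j=1,2),\label{tA}\\
 M^{\kappa,*}_{k,1}(\kappa[f,v])&\lesssim|m|^{1/6}\mu^{-1/6}N_m(f)\,|l|M^\kappa_{l,2}(v).\label{tB}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{p1} and \eqref{p3},
$[f,v]=ilUAv+O(|m|\mu^{8/15}Z(f)\sigma|\nabla v|)$. In \eqref{tA}, the first
term produces the factor $m^2\mu^{1/5}|l/k|^{1/2}$, and the second produces
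$|m|\mu^{8/15}\kappa^{1/2}$. This proves \eqref{tA}.

For \eqref{tB}, let $M^\kappa_{l,2}(v)=M^\kappa_{k,1}(w)=1$. For $r\ge1/2$ we
have $|f|\lesssim\sigma^{1/2}\rho\|\nabla f\|$. Hence \eqref{Msup} gives
\[
 \kappa\int_{r\ge1/2}\rho^2\big(|l||f_yv|+|m||fv_y|\big)|w|
 \lesssim\kappa^{1/2}\big(|l|+|m||k|^{-1/2}\big)\|\nabla f\| .
\]
The region $r\le1/2$ contributes at most
$\kappa\eps^{-1}\|\nabla f\|\sup_{r\le1/2}|w|$, which is $O(\|\nabla f\|)$ by
\eqref{Msup}. Now use $\|\nabla f\|\le(\mu/|m|)^{1/3}N_m(f)$.
\end{proof}

\subsection{A priori estimate}

\begin{proposition}\label{apriori}
There is $C_0$ with the following property. Let $K>0$, and let $\mu$ be small
depending on $K$. Let $G$ be given by \eqref{glue}, with
$G_0\in\overline{\mathcal U}$ and $\|G_1\|_{X_\eps}\le1$. Suppose that
$(\tilde\psi,T)$ solves \eqref{eqw}--\eqref{eqT} and the boundary conditions for
some $t\in[0,1]$, and that $\mathbb E+\mathbb V+\mathbb H\le K$. Then
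$\mathbb E+\mathbb V+\mathbb H\le C_0$, and $\mathcal G=\mathcal G(\tilde\psi,T)$
satisfies
\begin{equation}\label{meanerr}
 \|1_{r>3/4}\,\mathcal G-\mathcal F_0(G_0)\|_X+\|1_{r\le3/4}\,\mathcal G\|_{X_\eps}
 \le C_K\mu^{1/30}.
\end{equation}
\end{proposition}
\begin{proof}
We write $\mathsf e$ for any quantity bounded by $C_K\mu^{1/30}$. Note that
$\sum m^4Z(\psi_m)\le K$.

\smallskip
\noindent\textbf{Step 1.} \emph{Temperature.}
Apply Lemma~\ref{scalar} with $\kappa=1$ to each mode of \eqref{eqT}. The source
is $-t\sum_{m+l=k}[\psi_m,T_l]$. For $j=2$, use \eqref{tA} for all pairs. For
$j=1$, use \eqref{tA} when $|m|\le|l|$, and \eqref{tB} when $|m|>|l|$. Since
$\frac{14}3+\frac16\le5$ and $g$ is smooth, we get $\mathbb H\le C+\mathsf e$.

\smallskip
\noindent\textbf{Step 2.} \emph{Vorticity.}
Apply Lemma~\ref{scalar} with $\kappa=1/\mu$ to \eqref{eqw}. As in Step~1, the
quadratic term contributes $\mathsf e$. The term $\partial_1T$ contributes
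$C\mathbb H$. The source $ikG\psi_k/(\mu r)$ has dual norm at most
$\lambda^{1/2}\|\rho^jG\psi_k/(r\sigma^{1/2})\|$. For $j=2$, this is
$O(|k|^{1/2}\mu^{1/30}Z(\psi_k))$ by \eqref{p1}. For $j=1$, use
$|\psi_k|\lesssim\sigma^{1/2}\rho\|\nabla\psi_k\|$ when $r\ge1/2$, and
\eqref{adm} and \eqref{modes} otherwise. This gives the bound
$C\lambda^{1/6}N_k(\psi_k)$. Both contributions sum to $\mathsf e$.

For the boundary term, put $\ell=(\delta^{-1}+\eps|k|)^{-1}\le\delta$. The trace
inequality on $0<y<\ell$ gives, for any $\eta>0$,
\begin{align*}
 \ell^{-1/2}|\omega_k|_{y=0}
 &\le\eta\|\nabla\omega_k\|+C_\eta\ell^{-1}\delta^{1/2}N_k(\psi_k)\\
 &\le\eta\|\nabla\omega_k\|+C_\eta|k|\mu^{-1/6}N_k(\psi_k).
\end{align*}
The first term is absorbed, and the second sums to $O(\mu^{1/6}\mathbb E)$.
Thus $\mathbb V\le C\mathbb H+\mathsf e$.

\smallskip
\noindent\textbf{Step 3.} \emph{Stream function.}
For $h\in H_0^2$ of mode $k$, equation \eqref{eqw} reads
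\[
 \mathcal L_k(\psi_k,h)+\frac t2\sum_{m+l=k}\mathcal B(\psi_m,\psi_l;h)
 =-t\int T\partial_1\bar h .
\]
By \eqref{Msup}, the right side is bounded by
\[
 \sum_\pm\|T_{k\pm1}/\sigma_k\|\|\sigma_k\nabla h\|
 \lesssim\delta_k\sum_\pm M^1_{k\pm1,1}(T_{k\pm1})\,|h|_k .
\]
Multiply the equation by $k^5$ and put $\phi_k=k^5\psi_k$. The form
$\mathcal B$ is symmetric in its first two arguments, and
$|k^5-m^5-l^5|\lesssim|m|l^4$ for $|m|\le|l|$. Hence \eqref{Bcrude} gives
\begin{equation}\label{top}
 \mathcal L_k(\phi_k,h)+t\sum_{m+l=k}\mathcal B(\psi_m,\phi_l;h)=O(b_k|h|_k),
 \quad\sum b_k\le\mu^{1/3}(C\mathbb H+\mathsf e).
\end{equation}

Let $A=t\sum_mA(\psi_m)$ and $\phi=\sum\phi_k$. By \eqref{mult}, the operator
$v\mapsto P(Av)$ has norm $\mathsf e$ for the norm $\sum N_k(v_k)$. So there is a
mean-free $\varphi$ with
\[
 \phi=\varphi+P(A\varphi)=(1+A)\varphi-\langle A\varphi\rangle,
\]
and $\sum N_k(\varphi_k)$ is within a factor $2$ of $\mu^{1/3}\mathbb E$. The sum
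$\Sigma=\sum N_k^+(\varphi_k)$ is finite, because Hardy's inequality and
\eqref{modes2} give $N_k^+\le C_{\eps,\mu}N_k$.

In \eqref{top}, apply \eqref{Lsplit} to $(A\varphi)_k$ and \eqref{Bmain} to the
sum. With new numbers $b_k$ obeying the same bound,
\[
 \mathcal L_k(\varphi_k,h)+\frac{ik}\mu\int W_k\bar h_y=O(b_k|h|_k),
\]
where $W=\W(U(1+A),\phi)-\W(U,\varphi)$. The cancellation is the identity
\[
 \W\big(U(1+A),(1+A)\varphi\big)=(1+A)^2\,\W(U,\varphi).
\]
For $k\ne0$ it gives
\[
 W_k=\big((2A+A^2)\W(U,\varphi)\big)_k-\W\big(UA_k,\langle A\varphi\rangle\big).
\]
By \eqref{Abounds}, $\sum_n(1+|n|)\|(2A+A^2)_n\|_{L^\infty}\le\mathsf e$. Also
$\lambda_k^{1/2}\sigma_k^{-1}\lesssim(1+|k-l|)\lambda_l^{1/2}\sigma_l^{-1}$. These
two facts control the first term. For the second we use \eqref{Wcrude} twice,
first to see that $\|\nabla\langle A\varphi\rangle\|\lesssim\mu^{1/3}\Sigma$.
Altogether,
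\[
 \sum_k\lambda_k^{1/2}\|W_k/\sigma_k\|\le\mathsf e\,\Sigma .
\]
Proposition~\ref{shear} now gives
$\Sigma\le\mathsf e\Sigma+\mu^{1/3}(C\mathbb H+\mathsf e)$. Therefore
$\mathbb E\le C\mathbb H+\mathsf e$. With Steps~1 and~2, this proves the first
claim.

\smallskip
\noindent\textbf{Step 4.} \emph{Mean flow.}
Let $\Theta$ correspond to $U_0$. The function $\frac i2\chi\Theta e^{i\theta}$
has the same boundary value as $T_1$. By \eqref{Thdecay} and
$|U-U_0|\lesssim\eps$, its image $F$ under $iU-\Delta$ satisfies
$\|\rho^2F\|\lesssim\eps$. Lemma~\ref{scalar} and \eqref{tA} give
$M^1_{1,2}(T_1-\frac i2\chi\Theta e^{i\theta})\le\mathsf e$. Hence
\[
 \big\|\rho^2\big(\langle T\cos\theta\rangle+\chi\mathcal F_0(G_0)\big)\big\|\le\mathsf e .
\]
By \eqref{p1},
\[
 \big\|\rho^2(\mu r)^{-1}\langle\tilde\psi_\theta\tilde\omega\rangle\big\|
 \lesssim\mu^{-7/15}\sum|m|Z(\psi_m)\|\rho^2\sigma\omega_{-m}\|\le\mathsf e .
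\]
By \eqref{Thdecay}, the part of $\mathcal F_0(G_0)$ in $y\ge1/(4\eps)$ has norm
$O(e^{-\gamma/(4\eps)})$ in $X$. Finally, \eqref{Msup} and \eqref{p1} give
$\rho|\mathcal G|\le C_K\mu^{-1}\eps^{-1/2}e^{-\gamma/(4\eps)}$ for $r\le3/4$.
These bounds prove \eqref{meanerr}.
\end{proof}

\subsection{Nonlinear solvability}

\begin{proposition}\label{exist}
For small $\mu$ and $\eps\le\mu^4$, problem \eqref{scaled} has a smooth solution
with $\mathbb E+\mathbb V+\mathbb H\le C_0$. Its mean flow is given by
\eqref{glue}, with $G_0\in\mathcal U$ and $\|G_1\|_{X_\eps}<1$.
\end{proposition}
\begin{proof}
Let $E$ be the space of real pairs $(\tilde\psi,T)$ such that $\tilde\psi$ has
only nonzero even modes, $T$ has only odd modes, and
$\partial_\theta^n(\tilde\psi,T)\in(H^3\cap H_0^2)\times H^1$ for $n\le7$. The
quantities $\mathbb E,\mathbb V,\mathbb H$ are continuous on $E$. On
$\overline{\mathcal U}\times X_\eps\times E$, define
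$\Phi_t(G_0,G_1,\tilde\psi,T)=(G_0^\sharp,G_1^\sharp,\psi^\sharp,T^\sharp)$ by
\begin{align*}
 \Delta^2\psi^\sharp&=\mu^{-1}\big(U\tilde\omega_\theta-r^{-1}G\tilde\psi_\theta
 +tP[\tilde\psi,\tilde\omega]\big)+tP\partial_1T,\qquad\psi^\sharp\in H_0^2,\\
 \Delta T^\sharp&=UT_\theta+t[\tilde\psi,T],\qquad T^\sharp|_{y=0}=g,\\
 G_0^\sharp&=(1-t)\mathcal F_0(G_0)+t\,1_{r>3/4}\,\mathcal G(\psi^\sharp,T^\sharp),\\
 G_1^\sharp&=t\,1_{r\le3/4}\,\mathcal G(\psi^\sharp,T^\sharp).
\end{align*}
The right sides of the first two equations lie in $L^2$, together with seven
angular derivatives. Thus
$\partial_\theta^n(\psi^\sharp,T^\sharp)\in H^4\times H^2$ for $n\le7$. For fixed
$\eps$ and $\mu$, it follows that $\Phi_t$ is a compact homotopy on bounded sets.

Let $\mathcal D$ be the open set where $G_0\in\mathcal U$,
$\|G_1\|_{X_\eps}<1$, and $\mathbb E+\mathbb V+\mathbb H<K:=C_0+1$. Take $\mu$ so
small that the right side of \eqref{meanerr} is less than $\min(1,\eta_0)$. By
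Propositions~\ref{apriori} and~\ref{degree-ode}, $\Phi_t$ has no fixed point on
$\partial\mathcal D$. The fixed points in $\mathcal D$ are bounded in
$H^3\times H^1$. Since $\partial_\theta$ commutes with $\Delta$, each application
of elliptic regularity bounds one more angular derivative. So they are bounded
in $E$, and the degree of $\mathrm{Id}-\Phi_t$ on $\mathcal D$, intersected with a
large ball, is independent of $t$.

At $t=0$ the first two components decouple and give $G_0=\mathcal F_0(G_0)$ and
$G_1=0$. The other equations are linear. By Proposition~\ref{shear} and
Lemma~\ref{scalar}, for every admissible $G$ they have trivial kernel, and their
solution has $\tilde\psi=0$ and $\mathbb H\le C_0$. In these equations, deform $G$
linearly to a fixed admissible function, and deform $g$ to $0$. No fixed point
reaches $\partial\mathcal D$, and the final map is a product. The degree is
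therefore $\pm\deg(\mathrm{Id}-\mathcal F_0,\mathcal U,0)\ne0$.

Hence $\Phi_1$ has a fixed point in $\mathcal D$. It solves
\eqref{eqw}--\eqref{eqG} with $t=1$, and gives a weak solution
$(\psi,T)\in H^3\times H^2$ of \eqref{scaled}. Elliptic regularity shows that
this solution is smooth.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}
Take the solution from Proposition~\ref{exist}, and recover the pressure from
the momentum equation. Put $a=U(1/\eps)$ and $\Omega=\eps^{-2}a$. By
\eqref{cone} and $|U-U_0|\lesssim\eps$, we have $1/2\le a\le C$. By
\eqref{Ubounds}, \eqref{Msup}, and Lemma~\ref{point},
\begin{equation}\label{final}
 |U-a|+|U'|+|T|+|\tilde\omega|\lesssim\rho^{-1/2},\qquad
 |\nabla\tilde\psi|+|\nabla\tilde\psi_\theta|\lesssim\rho^{-1/2}+\eps,
\end{equation}
and $|\tilde\psi|+|\tilde\psi_\theta|\lesssim1$. With \eqref{UG}, this gives
\eqref{core}.

The Dirichlet integral of $T$ over $B_1$ equals $2\pi\eps^{-1}\|\nabla T\|^2$, and
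$\|\nabla T\|\le\mathbb H\le C_0$. Conversely, $|T_1|=1/2$ at the wall and
$|T_1|\lesssim\rho^{-1/2}$. So $|T_1|\le1/4$ at a fixed value of $y$, and
$\|\nabla T\|\ge\|\nabla T_1\|\gtrsim1$. This proves \eqref{nu}.

For \eqref{wood}, fix $\mu$ and take any sequence $\eps\to0$. We use the bounds
on $\mathbb E,\mathbb V,\mathbb H$, and $G$. Along a subsequence, $a$ converges, and
$\psi,\psi_y,\psi_{yy},T$ and their first angular derivatives converge locally
uniformly in $y\ge0$. Keep the same letters for the limits, and put $u=\psi_y$.
By \eqref{final}, the functions $u-a$, $u_\theta$, $u_y$, and $T$ decay
exponentially, and $\psi_\theta$ is bounded. Also $\rho u_{yy}\in L^2$. The limit
of \eqref{scaled} is
\[
 \partial_y\big(uu_\theta-\psi_\theta u_y-\mu u_{yy}-\mu T\cos\theta\big)=0 .
\]
The expression in parentheses is square integrable, so it vanishes. Multiply it
by $\psi$ and integrate over $(0,2\pi)\times(0,\infty)$. The inertial terms form
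the Jacobian of $\psi^2/2$ and $u-a$, whose integral is zero. Moreover,
$\iint\psi u_{yy}=-\iint uu_y=-\pi a^2$. Hence
\[
 \pi a^2=\int_0^{2\pi}\!\!\int_0^\infty\psi T\cos\theta\,\ud y\,\ud\theta .
\]
Before the limit,
$\int_{B_1}x_1\Psi T\,\ud x=\iint r^2\psi T\cos\theta\,\ud y\,\ud\theta$, and the
integrand is $O((1+y)\rho^{-1/2})$. Since $\Omega^2=a^2\Ra$, $a\ge1/2$, and the
sequence was arbitrary, dominated convergence gives \eqref{wood}.
\end{proof}

\end{document}
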